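\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\G}{\mathcal G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Lifting problems for Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Suppose that some elements of a quotient $C^*$-algebra satisfy a
system of relations. A central task of lifting theory is to decide
for which systems they must have preimages satisfying the same
relations. Shulman \cite{Sh} proved that this is so for the system
$x^n=0$, $\|x\|\le 1$. Few systems lift from all quotients, so one
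also considers quotients of the form $\prod A_n/\bigoplus A_n$ alone.
Lifting from these means that approximate solutions are close to exact
ones. The universal $C^*$-algebra of the system is then called weakly
semiprojective (see \cite{Loring}).

This paper concerns the relations that define a countable group
$\Gamma$. An {\it asymptotic representation} of $\Gamma$ is a sequence
of maps $u_n$ from $\Gamma$ to the unitary groups $U(A_n)$ of unital
$C^*$-algebras such that
$$\|u_n(g)u_n(h)-u_n(gh)\|\to 0 \qquad (g,h\in\Gamma).$$
It is {\it liftable} if there are homomorphisms
$\pi_n:\Gamma\to U(A_n)$ with $\|u_n(g)-\pi_n(g)\|\to 0$ for all $g$.
The full group $C^*$-algebra $C^*(\Gamma)$ is weakly semiprojective
exactly when all asymptotic representations are liftable. If this
holds whenever the $A_n$ are matrix algebras, $\Gamma$ is called {\it
matricially stable}, or stable in the operator norm.

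Groups with Kazhdan's property (T) are a natural test case, because
their exact representations are rigid.

\begin{problem}\label{problem}
Is there an infinite Kazhdan group whose $C^*$-algebra is weakly
semiprojective? Is there an infinite residually finite Kazhdan group
which is matricially stable?
\end{problem}

For other norms the answer to the second question goes both ways. It
is negative for the normalized Hilbert--Schmidt norm \cite{BL} and
positive for the unnormalized one \cite{DGLT,BLSW}. The proof in
\cite{BL} removes one dimension from an irreducible representation,
and the resulting error is not small in the operator norm.

In the operator norm, Eilers, Shulman and S\o rensen \cite{ESS} showed
that finitely generated virtually free groups have semiprojective
$C^*$-algebras. They also obtained many negative results from winding
numbers, extending Voiculescu's example for $\Z^2$ \cite{V83}.
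Dadarlat \cite{Dad} proved that a finitely generated linear group is
not matricially stable if it has rational cohomology in a positive
even degree. Bader, Lubotzky, Sauer and Weinberger \cite{BLSW} used
this obstruction for most cocompact lattices in semisimple Lie groups.
It does not apply to $SL_3(\Z)$, whose rational cohomology is trivial,
and to our knowledge the question was open for this group. Some
hypothesis such as residual finiteness is needed: there are infinite
Kazhdan groups that are matricially stable because all their
asymptotic matrix representations are trivial \cite{FSS}.

We answer both parts of Problem \ref{problem} in the negative. In fact
{\it if $\Gamma$ contains an infinite Kazhdan subgroup, then
$C^*(\Gamma)$ is not weakly semiprojective, and if $\Gamma$ is also
residually finite, then it is not matricially stable} (Theorem
\ref{main}). It follows that a Kazhdan group is matricially stable
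only for a trivial reason (Corollary \ref{classification}). Our
examples are continuous deformations of exact representations, so no
homotopy invariant detects them.

The method also applies when the dimension is allowed to grow. Call
representations $\pi_n:\Gamma\to U(d_n')$ a {\it dilation} of
$u_n:\Gamma\to U(d_n)$ if there are isometries $V_n$ with
$\|V_n^*\pi_n(g)V_n-u_n(g)\|\to0$ for all $g$. The group is {\it very
flexibly stable} if every asymptotic matrix representation has a
dilation, and {\it flexibly stable} if one can arrange $d_n'/d_n\to1$.
Cohomology does not obstruct these properties: $\Z^2$ is flexibly
stable \cite{LS}, and limit groups and finitely generated $3$-manifold
groups are very flexibly stable \cite{FW}. We show that lattices in
centre-free simple Lie groups of higher rank are not flexibly stable
(Theorem \ref{flexible}). We also show that a residually finite group
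containing $SL_3(\Z)$ or $F_2\times F_2$ is not very flexibly stable
(Corollary \ref{examples}). For the group $F_2\times F_2$ itself this
is not new; see \cite{Io21,Io26} and also \cite{Roy}. We do not know
whether some infinite residually finite Kazhdan group is flexibly
stable.

The construction draws on three known ideas. The first is the
Pytlik--Szwarc deformation of the regular representation of a free
group \cite{PS}, in Valette's cocycle form \cite{Val}. Burger, Ozawa
and Thom \cite{BOT} induced it to larger groups. The second is the use
of random forests in place of free subgroups, as in \cite{GL,EM}; our
estimate for them is of the kind used in \cite{PSN}. The third is to
let the parameter of a homotopy vary slowly in space, as in
\cite{V91,CH}. Together they give a local change of an exact
representation which is almost multiplicative and contains arbitrary
prescribed unitaries in a corner. Property (T) does not allow a nearby
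exact representation to contain them.

\section{Forests}

Throughout, $\Gamma$ is a countably infinite group and $\lambda$ is
its left regular representation. We fix a symmetric length function
$|\cdot|$ on $\Gamma$ whose balls $B(R)=\{x:|x|\le R\}$ are finite.
For a finite set $B\subset\Gamma$ and a unital $C^*$-algebra $D$, let
$M_B(D)\subset \mathcal B(\ell^2\Gamma)\otimes D$ be the algebra of
matrices $(a_{x,y})$ supported in $B\times B$.

Let $\mathcal F$ be a finite forest with vertex set $B\subset\Gamma$.
Suppose that for adjacent $x,y$ we are given unitaries
$\rho(x,y)=\rho(y,x)^*$ in a $C^*$-algebra $Q$ and angles
$\theta(x,y)=\theta(y,x)\in[0,\pi/2)$. Let $c(x,y)\in 1+M_B(Q)$ be the
unitary which differs from $1$ only in the rows and columns $x,y$,
where it equals
$$\begin{pmatrix}\cos\theta(x,y)&\sin\theta(x,y)\,\rho(x,y)\\
-\sin\theta(x,y)\,\rho(y,x)&\cos\theta(x,y)\end{pmatrix}.$$
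If $x=x_0,x_1,\dots,x_k=y$ is a geodesic, put
$c(x,y)=c(x_0,x_1)\cdots c(x_{k-1},x_k)$.

An orientation of the edges of $\mathcal F$ is {\it admissible} if at
most one edge leaves each vertex. Each component then has exactly one
vertex that no edge leaves, its {\it root}, and all edges point
towards it. The restriction of an admissible orientation to a
subforest is admissible. For admissible $o,o'$, let $c(\theta;o,o')$
be the product over all components of the unitaries $c(x,y)$, where
$x$ and $y$ are the roots of the component for $o$ and $o'$. These
factors act on disjoint sets of coordinates.

\begin{lemma}\label{rotation}
{\rm(a)} $c(\theta;o,o')$ does not change if $\mathcal F$ is replaced
by a subforest containing all edges with $\theta\ne0$.

{\rm(b)} $c(\theta;o,o')\,c(\theta;o',o'')=c(\theta;o,o'')$.

{\rm(c)} If $x=x_0,\dots,x_k=y$ is a geodesic, the $(x,y)$ entry of
$c(x,y)$ is
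$$\prod_{j=1}^k\sin\theta(x_{j-1},x_j)\,\rho(x_{j-1},x_j).$$

{\rm(d)} If $\sin\theta\le q$ and $\sin\theta'\le q$ on all edges,
where $q<1$, then
$$\|c(\theta;o,o')-c(\theta';o,o')\|\le
\frac{2}{1-q}\,\|\theta-\theta'\|_\infty .$$
\end{lemma}

\begin{proof}
The geodesic between the two roots of a component consists of the
edges on which $o$ and $o'$ differ. So its edges in a subtree form the
geodesic between the two roots of that subtree. Edges with $\theta=0$
contribute the factor $1$, and (a) follows. For adjacent vertices
$c(y,x)=c(x,y)^{-1}$. Hence $c(x,y)$ can be computed along any path
from $x$ to $y$, which gives (b).

For (c) and (d) it suffices to consider one geodesic $x_0,\dots,x_k$.
Conjugating by the diagonal unitary with entries
$\rho(x_0,x_1)\cdots\rho(x_{j-1},x_j)$, we may assume that $Q=\C$ and
$\rho=1$. Write $\delta_j$ for the basis vector at $x_j$, $e_{i,j}$
for the matrix units, $\theta_j=\theta(x_{j-1},x_j)$, and
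$$c_j=c(x_{j-1},x_j)=\exp\big(\theta_j(e_{j-1,j}-e_{j,j-1})\big).$$
Put $\xi_0=\delta_0$ and $\xi_j=c_1\cdots c_j\delta_j$. Since
$c_1\cdots c_{j-1}$ fixes $\delta_j$,
$$\xi_j=\cos\theta_j\,\delta_j+\sin\theta_j\,\xi_{j-1}.$$
This proves (c). It also shows that
$|\langle\xi_j,\delta_i\rangle|\le q^{j-i}$ for $i\le j$, while
$\langle\xi_j,\delta_i\rangle=0$ for $i>j$.

Now move the angles linearly from $\theta$ to $\theta'$ and
differentiate $c=c_1\cdots c_k$. We get $\dot c\,c^*=X-X^*$, where
$X\delta_0=0$ and $X\delta_j=\dot\theta_j\xi_{j-1}$. The matrix $X$ is
strictly upper triangular, and the entries of its $i$-th superdiagonal
have modulus at most $q^{i-1}\|\theta-\theta'\|_\infty$. Thus
$\|X\|\le\|\theta-\theta'\|_\infty/(1-q)$, and (d) follows.
\end{proof}

By a {\it random graph} we mean a probability space $(Z,\nu)$ with a
measure preserving action of $\Gamma$, together with a measurable
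family of graphs $\G_z$ on the vertex set $\Gamma$ such that
$\G_{gz}=g\G_z$. The edges of $\G_z$ are arrows, each with one of the
colours $1,\dots,r$. Cycles may traverse arrows in either direction,
and loops and double edges count as cycles. The orientations
considered above are unrelated to the directions of the arrows. We put
$$Z_{i,g}=\{z:\ \G_z \text{ has an arrow of colour $i$ from $e$ to
$g$}\}.$$

\begin{lemma}\label{graph}
Let $\Lambda\le\Gamma$ be non-amenable and let $r\ge10$. There is a
finite set $E\subset\Lambda$ such that for every $L$ there is a random
graph with $r$ colours and the following properties.

{\rm(a)} All arrows have the form $x\to xg$ with $g\in E$, and there
are no cycles of length at most $L$.

{\rm(b)} Each vertex emits at most one arrow of each colour and
receives at most one arrow of each colour.

{\rm(c)} $\sum_{i,g}\nu(Z_{i,g})\ge r/5$.

\noindent If $\Gamma$ is residually finite, $Z$ can be chosen to be a
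finite orbit.
\end{lemma}

\begin{proof}
By Kesten's criterion \cite[Appendix G]{BHV} there is a finitely
supported symmetric probability measure $\mu$ on $\Lambda$ with
$\|\lambda(\mu)\|<1$. Passing to a convolution power, we may assume
$s=\|\lambda(\mu)\|\le 1/(4r)$. Then $\mu^{*k}(g)\le s^k$ for all $k$
and $g$. Let $E$ be the support of $\mu$.

Let $Z$ be the space of maps $z:\Gamma\times\{1,\dots,r\}\to E$, with
the action $(gz)(x,i)=z(g^{-1}x,i)$. Let $\nu$ make the coordinates
independent with law $\mu$. For each pair $(x,i)$ draw an arrow of
colour $i$ from $x$ to $xz(x,i)$. Then delete, simultaneously, every
arrow that lies on a cycle of length at most $L$ and every arrow that
has the same colour and endpoint as another one. The remaining graph
$\G_z$ satisfies (a) and (b).

Consider the arrow drawn for $(e,i)$. Given that it ends at $g$, the
probability that no other arrow of colour $i$ ends there is
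$$\prod_{x\ne e}\big(1-\mu(x^{-1}g)\big)\ge\frac14,$$
because $1-t\ge4^{-t}$ for $0\le t\le1/2$. A cycle of length $k$
starting with this arrow is described by its vertices
$e=x_0,x_1,\dots,x_k=e$ and by the colours and directions of the other
$k-1$ arrows. Distinct arrows come from distinct coordinates of $z$,
so such a cycle occurs with probability at most
$\prod_j\mu(x_{j-1}^{-1}x_j)$. Hence the arrow lies on a cycle with
probability at most
$$\sum_{k\ge1}(2r)^{k-1}\mu^{*k}(e)\le\frac{s}{1-2rs}\le\frac1{2r}.$$
It therefore survives with probability at least $1/4-1/(2r)\ge1/5$.
This gives (c).

The sets $Z_{i,g}$ depend only on the coordinates over some finite set
$C\subset\Gamma$. If $\Gamma$ is residually finite, take a finite
quotient $G$ into which $C$ injects. Choose independent coordinates
with law $\mu$ on $G\times\{1,\dots,r\}$ and pull them back to
$\Gamma$. This gives a finitely supported invariant measure on $Z$
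with the same marginal over $C$, so it satisfies (c). It is an average
of uniform measures on finite orbits, and one of these satisfies (c).
\end{proof}

\section{Asymptotic representations}

If $\kappa:\Gamma\to U(D)$ is a homomorphism, $\alpha_g$ denotes
conjugation by $\lambda(g)\otimes\kappa(g)$ on
$\mathcal B(\ell^2\Gamma)\otimes D$.

\begin{prop}\label{cocycle}
Let $R\ge1$, and let $(\G_z)$ be a random graph with no cycles inside
$B(2R)$. Let $N$ be a $C^*$-algebra containing $L^\infty(Z)$ unitally,
and let $\kappa:\Gamma\to U(N)$ be a homomorphism implementing the
action on $L^\infty(Z)$. Let $\rho_1,\dots,\rho_r$ be unitaries in a
$C^*$-algebra $Q$, and put $D=N\otimes Q$. Then there are unitaries
$w^t(g)\in1+M_{B(R)}(D)$, for $g\in\Gamma$ and $0\le t<\pi/2$, with
the following properties.

{\rm(a)} For $|g|,|h|\le R/3$,
$$\|w^t(g)\,\alpha_g(w^t(h))-w^t(gh)\|\le\frac{4|g|}{(1-\sin t)R}.$$

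{\rm(b)} For $|g|\le R$,
$$w^t(g)_{e,g}\,(1_{Z_{i,g}}\otimes 1)=
\sin\big(t(1-|g|/R)\big)\,1_{Z_{i,g}}\otimes\rho_i .$$

{\rm(c)} $w^0(g)=1$, and $\|w^t(g)-w^{t'}(g)\|\le4|t-t'|$ for
$t,t'\le\pi/6$.
\end{prop}

\begin{proof}
For an arrow $x\to y$ of colour $i$ put $\rho(x,y)=\rho_i$ and
$\rho(y,x)=\rho_i^*$. Define the angles by
$$\theta(x,y)=t\,\big(1-\max\{|x|,|y|\}/R\big)_+ .$$
The restriction of $\G_z$ to $B(2R)$ is a forest. Choose an admissible
orientation $o_z$ of it for which $e$ is a root, by a rule that
depends only on this finite forest. Then $o_z^g=g\,o_{g^{-1}z}$ is an
admissible orientation of the restriction of $\G_z$ to $gB(2R)$, and
$g$ is one of its roots. For $|g|\le R$ we have $B(R)\subset gB(2R)$,
so we can put
$$w^t(g)(z)=c(\theta;o_z^e,o_z^g),$$
using the restriction of $\G_z$ to $B(R)$. This is a measurable
function of $z$ with finitely many values, so it defines an element of
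$1+M_{B(R)}(D)$. For $|g|>R$ put $w^t(g)=1$. Statements (b) and (c)
follow from Lemma \ref{rotation}(c),(d).

Let $|g|,|h|\le R/3$, and put $\theta^g(x,y)=\theta(g^{-1}x,g^{-1}y)$.
Since $g\,o^h_{g^{-1}z}=o_z^{gh}$,
$$\alpha_g(w^t(h))(z)=\lambda(g)\,w^t(h)(g^{-1}z)\,\lambda(g)^*
=c(\theta^g;o_z^g,o_z^{gh}).$$
Both $\theta$ and $\theta^g$ are supported in $B(4R/3)$. This ball is
contained in each of $B(2R)$, $gB(2R)$ and $ghB(2R)$. By Lemma
\ref{rotation}(a) we may compute all three unitaries in (a) on the
restriction of $\G_z$ to it. We have
$\|\theta^g-\theta\|_\infty\le t|g|/R\le2|g|/R$. By Lemma
\ref{rotation}(d), replacing $\theta^g$ by $\theta$ costs at most the
right-hand side of (a). After this replacement the difference vanishes
by Lemma \ref{rotation}(b).
\end{proof}

Suppose that for each $n$ we have a finite set $B_n\subset\Gamma$, a
homomorphism $\kappa_n:\Gamma\to U(D_n)$ and unitaries
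$w_n(g)\in1+M_{B_n}(D_n)$. We call $(w_n)$ an {\it asymptotic cocycle}
if
$$\|w_n(g)\,\alpha_g(w_n(h))-w_n(gh)\|\to0\qquad(g,h\in\Gamma).$$
Since its supports are finite, it can be moved into a finite algebra.
By a {\it tracial algebra} we mean a von Neumann algebra with a
faithful normal tracial state $\tau$.

\begin{lemma}\label{transfer}
Given finite sets $B_n\subset\Gamma$, there are tracial algebras
$P_n$, homomorphisms $\sigma_n:\Gamma\to U(P_n)$, non-zero projections
$p_n\in P_n$ and $*$-homomorphisms $j_n:M_{B_n}(\C)\to P_n$ with the
following property. For any asymptotic cocycle $(w_n)$ with supports
$B_n$, the formula
$$u_n(g)=\big(1+(j_n\otimes\mathrm{id})(w_n(g)-1)\big)\,
\big(\sigma_n(g)\otimes\kappa_n(g)\big)$$
defines an asymptotic representation in $P_n\otimes D_n$, and
\begin{equation}\label{corner}
(p_n\otimes1)\,u_n(g)\,(p_n\otimes1)=
p_n\otimes w_n(g)_{e,g}\,\kappa_n(g)\qquad(|g|\le n).
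\end{equation}
If $\Gamma$ is residually finite, the $P_n$ can be chosen to be matrix
algebras and the $p_n$ to have rank one.
\end{lemma}

\begin{proof}
Put $C=B(n)\,(B_n\cup\{e\})$. We choose $P_n,\sigma_n,p_n$ so that the
projections $\sigma_n(x)p_n\sigma_n(x)^*$, $x\in C$, are pairwise
orthogonal. In general, take the crossed product of the Bernoulli
shift $\{0,1\}^\Gamma$. Let $p_n$ be the indicator of the set of
configurations equal to $1$ at $e$ and to $0$ on
$C^{-1}C\setminus\{e\}$. In the residually finite case, take the
regular representation of a finite quotient into which $C$ injects,
and let $p_n$ be the projection onto $\delta_e$.

Then $j_n(e_{x,y})=\sigma_n(x)p_n\sigma_n(y)^*$ defines a
$*$-homomorphism on $M_C(\C)$. For $a\in M_{B_n}(\C)$ and $|g|\le n$
it satisfies
$$j_n(\lambda(g)a\lambda(g)^*)=\sigma_n(g)j_n(a)\sigma_n(g)^*.$$
Extend $j_n\otimes\mathrm{id}$ unitally to $\C1+M_C(D_n)$. For
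$|g|\le n$ we obtain
$$\|u_n(g)u_n(h)-u_n(gh)\|\le\|w_n(g)\,\alpha_g(w_n(h))-w_n(gh)\|.$$
Formula (\ref{corner}) holds because $p_n=j_n(e_{e,e})$ and
$\sigma_n(g)p_n=j_n(e_{g,e})$.
\end{proof}

\section{Weak semiprojectivity}

Recall that $\Lambda$ is a Kazhdan group if it has a {\it Kazhdan
pair} $(S,\varepsilon)$. This is a finite set $S\subset\Lambda$ and a
number $\varepsilon>0$ such that
$\max_{s\in S}\|s\xi-\xi\|\ge\varepsilon\|\xi\|$ whenever $\xi$ is a
vector in a unitary representation and is orthogonal to the invariant
vectors. Kazhdan groups are finitely generated, any finite generating
set can serve as $S$, and infinite Kazhdan groups are non-amenable
\cite{BHV}. We need a version of the well known local rigidity of
their finite-dimensional representations (compare \cite{BOT}).

\begin{lemma}\label{rigid}
Let $(S,\varepsilon)$ be a Kazhdan pair for $\Lambda$, let $A$ be a
tracial algebra, and let $\pi,\pi':\Lambda\to U(A)$ be homomorphisms.
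If $\|\pi(s)-\pi'(s)\|<\varepsilon$ for all $s\in S$, then $\pi$ and
$\pi'$ are conjugate by a unitary in $A$.
\end{lemma}

\begin{proof}
Let $\Lambda$ act on $L^2(A)$ by $g\cdot\xi=\pi'(g)\xi\pi(g)^*$, and
let $P$ be the projection onto the invariant vectors. The vector
$T=P(1)$ lies in the closed convex hull of the orbit of $1$. Hence
$T\in A$, and $\pi'(g)T=T\pi(g)$. The kernel projection $f$ of $T$
commutes with $\pi(\Lambda)$. So right multiplication by $f$ commutes
with $P$, and $P(f)=Tf=0$. If $f\ne0$, then
$$\|s\cdot f-f\|_2=\|(\pi'(s)-\pi(s))f\|_2<\varepsilon\|f\|_2
\qquad(s\in S),$$
which is impossible. Thus the partial isometry in the polar
decomposition of $T$ is an isometry. It is unitary because $A$ is
finite, and it intertwines $\pi$ and $\pi'$.
\end{proof}

We also use two facts about the free group $F_r$ with generators
$a_1,\dots,a_r$ and regular representation $\lambda_r$. First, for any
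contractions $T_1,\dots,T_r$,
\begin{equation}\label{free}
\Big\|\sum_i T_i\otimes\lambda_r(a_i)\Big\|\le2\sqrt r .
\end{equation}
To see this, write
$\lambda_r(a_i)=e_i\lambda_r(a_i)+\lambda_r(a_i)f_i$, where $e_i$ and
$f_i$ project onto the words beginning with $a_i$ and with $a_i^{-1}$.
Each of the two resulting sums has norm at most $\sqrt r$. Second,
Haagerup and Thorbj\o rnsen \cite{HT} constructed finite-dimensional
unitary representations $\varphi_m$ of $F_r$ such that
$\|\varphi_m(a)\|\to\|\lambda_r(a)\|$ for all $a\in\C F_r$. They
define an embedding of $C^*_r(F_r)$ into a quotient
$\prod M_{k_m}/\bigoplus M_{k_m}$, and an embedding is completely
isometric. So if the $T_i$ are matrices, then
\begin{equation}\label{matrix}
\Big\|\sum_i T_i\otimes\varphi_m(a_i)\Big\|\le2\sqrt r+1
\quad\text{for all large } m.
\end{equation}

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group containing an infinite Kazhdan
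subgroup $\Lambda$. Then $C^*(\Gamma)$ is not weakly semiprojective.
If $\Gamma$ is residually finite, it is not matricially stable.
\end{theorem}

\begin{proof}
We prove the two statements together. In the residually finite case
all the algebras below will be matrix algebras.

Let $r=900$, and let $E\subset\Lambda$ be given by Lemma \ref{graph}.
For each $n$ take a random graph from that lemma with $L=|B(2n)|$. It
has no cycles inside $B(2n)$. We denote its probability space by
$(Z^n,\nu_n)$. Let $N_n$ be the von Neumann crossed product
$L^\infty(Z^n)\rtimes\Gamma$, or $\mathcal B(\ell^2Z^n)$ in the
residually finite case, and let $\kappa_n$ be the canonical
representation of $\Gamma$ in $N_n$. Take $P_n,\sigma_n,p_n$ from
Lemma \ref{transfer} for the sets $B_n=B(n)$.

Consider the partial isometries
$$v_{i,g}=1\otimes\kappa_n(g)^*1_{Z^n_{i,g}}\in P_n\bar\otimes N_n .$$
Fix $i$. By Lemma \ref{graph}(b), the sets $Z^n_{i,g}$, $g\in E$, are
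pairwise disjoint, and so are the sets $g^{-1}Z^n_{i,g}$. Thus the
$v_{i,g}$ have orthogonal initial projections and orthogonal final
projections. Since left and right multiplications commute, it follows
that
$$T_i\xi=\sum_{g\in E}(\sigma_n(g)\otimes\kappa_n(g))\,\xi\,v_{i,g}$$
defines a contraction on $L^2(P_n\bar\otimes N_n)$.

Now choose a tracial algebra $Q_n$ and unitaries
$\rho_1,\dots,\rho_r\in Q_n$ such that the operators
$U_i\eta=\eta\rho_i^*$ on $L^2(Q_n)$ satisfy
\begin{equation}\label{small}
\Big\|\sum_iT_i\otimes U_i\Big\|\le2\sqrt r+1=61 .
\end{equation}
In general we take the generators of the free group factor and use
(\ref{free}). In the residually finite case the $T_i$ are matrices. We
then take for $\rho_i$ the complex conjugate of $\varphi_m(a_i)$, with
$m$ large, and use (\ref{matrix}).

Put $A_n=P_n\bar\otimes N_n\bar\otimes Q_n$. Proposition \ref{cocycle}
with $R=n$ gives an asymptotic cocycle $(w^t_n)$ for each
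$t\in[0,\pi/6]$. Lemma \ref{transfer} turns it into an asymptotic
representation $u_n^t:\Gamma\to U(A_n)$. Here
$u^0_n=\sigma_n\otimes\kappa_n\otimes1$ is a homomorphism, and
\begin{equation}\label{lip}
\|u_n^t(g)-u_n^{t'}(g)\|\le4|t-t'| .
\end{equation}

For a map $u:E\to A_n$ define an operator $\Theta_n(u)$ on $L^2(A_n)$
by
$$\Theta_n(u)\,\xi=\sum_{i=1}^r\sum_{g\in E}
u(g)\,\xi\,(v_{i,g}\otimes\rho_i^*).$$
Its norm does not change when $u$ is conjugated by a unitary of $A_n$.
Moreover
\begin{equation}\label{cont}
\|\Theta_n(u)-\Theta_n(u')\|\le r|E|\max_{g\in E}\|u(g)-u'(g)\| ,
\end{equation}
where $r$ and $E$ do not depend on $n$. By (\ref{small}),
$\|\Theta_n(u_n^0)\|\le61$. On the other hand, let
$\xi=p_n\otimes1\otimes1$. By (\ref{corner}) and Proposition
\ref{cocycle}(b), for large $n$
$$\langle\Theta_n(u_n^{\pi/6})\xi,\xi\rangle=\|\xi\|_2^2\,
\sum_{i,g}\nu_n(Z^n_{i,g})\,
\sin\Big(\frac\pi6\Big(1-\frac{|g|}n\Big)\Big).$$
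Lemma \ref{graph}(c) now gives
\begin{equation}\label{large}
\liminf_n\|\Theta_n(u_n^{\pi/6})\|\ge r/10=90 .
\end{equation}

Let $(S,\varepsilon)$ be a Kazhdan pair for $\Lambda$. Choose
$0=t_0<\dots<t_l=\pi/6$ with $4(t_{k+1}-t_k)<\varepsilon$. Suppose
that each $(u_n^{t_k})_n$ is liftable, and let
$\pi_n^k:\Gamma\to U(A_n)$ be lifts, with $\pi_n^0=u_n^0$. By
(\ref{lip}), for large $n$ we have
$\|\pi_n^{k+1}(s)-\pi_n^k(s)\|<\varepsilon$ for all $k<l$ and
$s\in S$. Applying Lemma \ref{rigid} $l$ times, we see that the
restrictions of $\pi_n^l$ and $u_n^0$ to $\Lambda$ are conjugate in
$A_n$. Since $E\subset\Lambda$, this gives
$\|\Theta_n(\pi_n^l)\|\le61$. By (\ref{cont}),
$\limsup_n\|\Theta_n(u_n^{\pi/6})\|\le61$, which contradicts
(\ref{large}). So one of the asymptotic representations
$(u_n^{t_k})_n$ is not liftable.
\end{proof}

\begin{cor}\label{classification}
Let $\Lambda$ be a Kazhdan group.

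{\rm(a)} $C^*(\Lambda)$ is weakly semiprojective if and only if
$\Lambda$ is finite.

{\rm(b)} $\Lambda$ is matricially stable if and only if it has a
normal subgroup $K$ of finite index such that $\|u_n(g)-1\|\to0$ for
every $g\in K$ and every asymptotic matrix representation $(u_n)$.
\end{cor}

\begin{proof}
Finite-dimensional $C^*$-algebras are weakly semiprojective
\cite{Loring}. This gives the ``if'' parts, and Theorem \ref{main}
completes (a). Suppose that $\Lambda$ is matricially stable, and let
$K$ be the intersection of its subgroups of finite index. By Malcev's
theorem finitely generated linear groups are residually finite, so all
finite-dimensional representations of $\Lambda$ are trivial on $K$.
Hence asymptotic matrix representations tend to $1$ on $K$, and
$\Lambda/K$ is matricially stable. It is also a residually finite
Kazhdan group, so it is finite by Theorem \ref{main}.
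\end{proof}

\section{Flexible stability}

In this section $\Tr$ is the usual trace of a matrix, $\tr$ is the
normalized trace, and $\|X\|_2=\Tr(X^*X)^{1/2}$.

\begin{theorem}\label{flexible}
Let $\Lambda$ be a lattice in a connected simple Lie group with
trivial centre and real rank at least $2$. Let $\Gamma$ be a countable
residually finite group containing $\Lambda$. Then $\Gamma$ is not
flexibly stable. More precisely, there is an asymptotic representation
$u_n:\Gamma\to U(d_n)$ such that $d_n'/d_n\to\infty$ for every
dilation $\pi_n:\Gamma\to U(d_n')$.
\end{theorem}

\begin{proof}
By the Tits alternative $\Lambda$ contains free generators
$h_1,\dots,h_8$ of a free group. Put
$a=\frac14(h_7+h_7^{-1}+h_8+h_8^{-1})$, and let $\chi$ be the
indicator function of $[0.9,1]$. By Kesten's formula,
$\|\lambda(a)\|=\sqrt3/2<0.9$. Let $\beta(m)$ be the supremum of
$\tr\chi(\sigma(a))$ over the finite-dimensional irreducible
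representations $\sigma$ of $\Lambda$ with $\dim\sigma>m/2$.

We claim that $\beta(m)\to0$. Every extreme tracial state of
$C^*(\Lambda)$ is either the regular trace $\delta_e$ or of the form
$\tr\circ\,\sigma$ with $\sigma$ finite-dimensional and irreducible
\cite{BH}. Since $\Lambda$ is a Kazhdan group, for each such $\sigma$
there is a central projection $z_\sigma\in C^*(\Lambda)$ which is $1$
in $\sigma$ and $0$ in all other irreducible representations
\cite[Section 17.2]{BO}. In particular there are only countably many
such $\sigma$. A limit of traces of irreducible representations with
dimensions tending to infinity vanishes on every $z_\sigma$, so it is
$\delta_e$ (this is also proved in \cite{LSV}). The corresponding
spectral measures of $a$ therefore converge to a measure on
$[-\sqrt3/2,\sqrt3/2]$. This proves the claim.

The group $SL_3(\Z)$ has irreducible unitary representations of
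arbitrarily large finite dimension $m$. Given one, let
$\rho_1,\dots,\rho_6$ be the images of the six elementary matrices,
and let $\rho_7=\rho_8=1$. Let $\varepsilon$ be a Kazhdan constant for
the elementary matrices. If $Y:\C^m\to\mathcal H$ has rank at most
$m/2$ and $y_1,\dots,y_6$ are unitaries on $\mathcal H$, then
\begin{equation}\label{gap}
\sum_{i=1}^6\|y_iY-Y\rho_i\|_2^2\ge\frac{\varepsilon^4}{16}\,\|Y\|_2^2 .
\end{equation}
Indeed, let $\|Y\|_2=1$ and $\eta=\max_i\|y_iY-Y\rho_i\|_2$. The trace
norm of $Y^*Y-\rho_i^*Y^*Y\rho_i$ is at most $2\eta$. By the
Powers--St\o rmer inequality,
$\||Y|-\rho_i^*|Y|\rho_i\|_2^2\le2\eta$. The component of $|Y|$
orthogonal to the scalars has squared norm $1-(\Tr|Y|)^2/m\ge1/2$.
Hence $2\eta\ge\varepsilon^2/2$, which gives (\ref{gap}).

Apply Lemma \ref{transfer} to the sets $B_n=B(n^2)$, and let $k_n$ be
the size of the matrix algebra $P_n$. Then choose $\rho_1,\dots,\rho_8$
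as above in a dimension $m_n$ so large that $\beta(m_n)\le1/(nk_n)$.
The graph with arrows $x\to xh_i$ of colour $i$ is a forest, and we
regard it as a random graph with $Z$ a point. Apply Proposition
\ref{cocycle} with $N=\C$, $R=n^2$ and $\sin t=1-1/n$. Lemma
\ref{transfer} gives an asymptotic representation $(u_n)$ of dimension
$d_n=k_nm_n$. By (\ref{corner}), the compression of $u_n(h_i)$ to the
range of $p_n\otimes1$ is $\rho_i$ times a scalar tending to $1$.

Let $(\pi_n)$ be a dilation. Then there are isometries
$X_n:\C^{m_n}\to\C^{d_n'}$ with
$\|X_n^*\pi_n(h_i)X_n-\rho_i\|\to0$. Since the $\rho_i$ are unitary,
\begin{equation}\label{inter}
\|\pi_n(h_i)X_n-X_n\rho_i\|\to0\qquad(1\le i\le8).
\end{equation}
Decompose $\pi_n|_\Lambda$ into irreducible representations, and let
$f_n$ project onto the sum of those of dimension at most $m_n/2$.
Apply (\ref{gap}) to the component of $X_n$ in each of them and add.
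By (\ref{inter}) we get $\|f_nX_n\|_2^2=o(m_n)$. The projection
$e_n=\chi(\pi_n(a))$ commutes with $f_n$, and (\ref{inter}) for
$i=7,8$ gives
$$\|(1-e_n)X_n\|\le10\,\|(1-\pi_n(a))X_n\|\to0 .$$
Thus, for large $n$,
$$\frac{m_n}2\le\|e_n(1-f_n)X_n\|_2^2\le\Tr\big(e_n(1-f_n)\big)
\le\beta(m_n)\,d_n'\le\frac{d_n'}{nk_n}.$$
That is, $d_n'\ge nd_n/2$.
\end{proof}

\begin{theorem}\label{veryflexible}
Let $\Gamma$ be a countable residually finite group which is very
flexibly stable. Let $H\le\Gamma$ be a free group or a direct product
of two free groups. Then the restrictions to $H$ of the
finite-dimensional unitary representations of $\Gamma$ separate the
points of $C^*(H)$.
\end{theorem}

\begin{proof}
We may assume that $H$ is infinite. Let $F$ be a free group. On its
Cayley tree use the constant angle $\theta$ and the trivial unitaries
to define $c(x,y)$, and put $\psi_\theta(h)=c(e,h)\lambda_F(h)$. By
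Lemma \ref{rotation}, applied to finite subtrees, $\psi_\theta$ is a
representation, $\psi_0=\lambda_F$, and $\psi_\theta(h)$ is norm
continuous in $\theta\in[0,\pi/2)$, uniformly in $h$. Moreover
$$\langle\psi_\theta(h)\delta_e,\delta_e\rangle=(\sin\theta)^{\ell(h)},$$
where $\ell$ is the word length. Taking a tensor product if necessary,
we obtain representations $\psi_\theta$ of $H$ on $\ell^2H$ with the
same properties.

Fix $0<\theta<\pi/2$, a unitary representation $\rho$ of $H$ on a
separable Hilbert space $\mathcal H$, and a unit vector
$\xi\in\mathcal H$. For $t\in[0,1]$ let $\Pi_t$ be the representation
of $\Gamma$ induced from $\psi_{t\theta}\otimes\rho$. Because the
continuity above is uniform in $h$, each $\Pi_t(g)$ is norm continuous
in $t$. By Fell's absorption principle we can identify the space of
these representations with $\ell^2\Gamma\otimes\mathcal H$ so that
$\Pi_0=\lambda\otimes1$ and
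$$\langle\Pi_1(h)(\delta_e\otimes\xi),\delta_e\otimes\xi\rangle
=(\sin\theta)^{\ell(h)}\langle\rho(h)\xi,\xi\rangle
=:\omega_\theta(h)\qquad(h\in H).$$

Let $A$ be the separable $C^*$-algebra generated by all $\Pi_t(g)$ and
the compact operators. Let $(e_n)$ be an approximate unit of the
compact operators which is quasicentral for $A$. The formula
$f\otimes a\mapsto(f(e_n)a)_n$ defines a unital $*$-homomorphism
$$\Phi:C([0,1],A)\to\ell^\infty(A)/c_0(A).$$
For any $W\in C([0,1],A)$, the element $\Phi(W)$ is represented by a
sequence $W(0)+k_n$ with $k_n$ compact, and $\Phi(W)k=W(1)k$ for
compact $k$. Both facts are clear for elementary tensors and extend by
continuity.

The unitaries $W_g(t)=\Pi_t(g)\Pi_0(g)^*$ satisfy $W_g(0)=1$ and
$W_g\alpha_g(W_h)=W_{gh}$, where $\alpha_g$ is conjugation by
$\lambda(g)\otimes1$. Represent $\Phi(W_g)$ by a sequence
$w_n(g)=1+k_n(g)$ with $k_n(g)$ compact and $k_n(g)=0$ for $n<|g|$.
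After perturbations that tend to $0$, we may assume that for each $n$
all the $k_n(g)$ are supported on $\ell^2B_n\otimes\mathcal H_n$,
where $B_n$ is finite and $\mathcal H_n\ni\xi$ is finite-dimensional.
Using polar decomposition in this space, we may also assume that the
$w_n(g)$ are unitary. Then $(w_n)$ is an asymptotic cocycle with
$D_n=\mathcal B(\mathcal H_n)$ and trivial $\kappa_n$, and for
$h\in H$
$$\langle w_n(h)_{e,h}\,\xi,\xi\rangle\to
\langle W_h(1)(\delta_h\otimes\xi),\delta_e\otimes\xi\rangle
=\omega_\theta(h).$$

Lemma \ref{transfer} gives an asymptotic matrix representation $(u_n)$
and unit vectors $\xi_n$ with
$\langle u_n(h)\xi_n,\xi_n\rangle\to\omega_\theta(h)$. By assumption
$(u_n)$ has a dilation. So the state $\omega_\theta$ of $C^*(H)$ is a
limit of vector states of finite-dimensional representations of
$\Gamma$. It therefore vanishes on the common kernel $J$ of their
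restrictions to $H$. Letting $\theta\to\pi/2$, we see that the state
$\langle\rho(\cdot)\xi,\xi\rangle$ vanishes on $J$. Every state has
this form, so $J=0$.
\end{proof}

\begin{cor}\label{examples}
A countable residually finite group containing $SL_3(\Z)$ or
$F_2\times F_2$ is not very flexibly stable. This applies to
$SL_n(\Z)$ and $\mathrm{Aut}(F_n)$ for $n\ge3$, to $Sp_{2g}(\Z)$ for
$g\ge2$, and to the mapping class groups of closed orientable surfaces
of genus at least $2$.
\end{cor}

\begin{proof}
For $SL_3(\Z)$ we use an argument of Bekka \cite{Bekka}. Every
finite-dimensional unitary representation of $SL_3(\Z)$ factors
through some $SL_3(\Z/k\Z)$ (see \cite{BMS,Bekka}). Let $H$ be a free
subgroup of finite index in $SL_2(\Z)\subset SL_3(\Z)$, and let
$a\in C^*(H)$ be the average of its free generators and their
inverses. By Selberg's theorem (see \cite[Chapter 4]{Lub}) there is
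$\delta>0$ such that the spectrum of $a$ misses $(1-\delta,1)$ in all
representations of congruence quotients of $H$. But the
one-dimensional representations of $H$ show that the spectrum of $a$
in $C^*(H)$ is $[-1,1]$. So the conclusion of Theorem
\ref{veryflexible} fails for $H$.

It also fails for $H=F_2\times F_2$. Indeed, residual
finite-dimensionality of $C^*(F_2\times F_2)$ is equivalent to a
positive answer to Connes' embedding problem \cite{Oz}, and the answer
is negative \cite{MIP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLSW} U. Bader, A. Lubotzky, R. Sauer and S. Weinberger,
Stability and instability of lattices in semisimple groups, J. Anal.
Math. 151 (2023).

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the
congruence subgroup problem for $SL_n$ ($n\ge3$) and $Sp_{2n}$
($n\ge2$), Publ. Math. IH\'ES 33 (1967).

\bibitem{BL} O. Becker and A. Lubotzky, Group stability and property
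(T), J. Funct. Anal. 278 (2020).

\bibitem{Bekka} M. B. Bekka, On the full $C^*$-algebras of arithmetic
groups and the congruence subgroup problem, Forum Math. 11 (1999).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, Kazhdan's
Property (T), Cambridge University Press, 2008.

\bibitem{BH} R. Boutonnet and C. Houdayer, Stationary characters on
lattices of semisimple Lie groups, Publ. Math. IH\'ES 133 (2021).

\bibitem{BO} N. P. Brown and N. Ozawa, $C^*$-Algebras and
Finite-Dimensional Approximations, Amer. Math. Soc., 2008.

\bibitem{BOT} M. Burger, N. Ozawa and A. Thom, On Ulam stability,
Israel J. Math. 193 (2013).

\bibitem{CH} A. Connes and N. Higson, D\'eformations, morphismes
asymptotiques et $K$-th\'eorie bivariante, C. R. Acad. Sci. Paris 311
(1990).

\bibitem{Dad} M. Dadarlat, Obstructions to matrix stability of
discrete groups, Adv. Math. 384 (2021).

\bibitem{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky and A. Thom,
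Stability, cohomology vanishing, and nonapproximable groups, Forum
Math. Sigma 8 (2020).

\bibitem{ESS} S. Eilers, T. Shulman and A. P. W. S\o rensen,
$C^*$-stability of discrete groups, Adv. Math. 373 (2020).

\bibitem{EM} I. Epstein and N. Monod, Nonunitarizable representations
and random forests, Int. Math. Res. Not. (2009).

\bibitem{FSS} F. Fournier-Facio, R. Sauer and E. Schesler, Higher
Brin--Thompson groups are Kazhdan, arXiv:2610.09524.

\bibitem{FW} F. Fournier-Facio and R. Willett, The Local Lifting
Property, Property FD, and stability of approximate representations,
arXiv:2603.18456.

\bibitem{GL} D. Gaboriau and R. Lyons, A measurable-group-theoretic
solution to von Neumann's problem, Invent. Math. 177 (2009).

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, A new application of
random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group,
Ann. of Math. 162 (2005).

\bibitem{Io21} A. Ioana, Almost commuting matrices and stability for
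product groups, arXiv:2108.09589.

\bibitem{Io26} A. Ioana, Failure of the local lifting property for
$C^*(\mathbb F_2\times\mathbb F_2)$, arXiv:2611.36797.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen,
$\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.

\bibitem{LSV} A. Levit, R. Slutsky and I. Vigdorovich, Spectral gap
and character limits in arithmetic groups, preprint, 2023.

\bibitem{Loring} T. A. Loring, Lifting Solutions to Perturbing
Problems in $C^*$-Algebras, Fields Institute Monographs 8, Amer. Math.
Soc., 1997.

\bibitem{Lub} A. Lubotzky, Discrete Groups, Expanding Graphs and
Invariant Measures, Birkh\"auser, 1994.

\bibitem{LS} A. Lubotzky and G. Salomon, $\Z^2$ is flexibly stable in
the operator norm, arXiv:2607.17578.

\bibitem{Oz} N. Ozawa, About the QWEP conjecture, Internat. J. Math.
15 (2004).

\bibitem{PSN} I. Pak and T. Smirnova-Nagnibeda, On non-uniqueness of
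percolation on nonamenable Cayley graphs, C. R. Acad. Sci. Paris 330
(2000).

\bibitem{PS} T. Pytlik and R. Szwarc, An analytic family of uniformly
bounded representations of free groups, Acta Math. 157 (1986).

\bibitem{Roy} J. Roydor, $C^*(\mathbb F_2\times\mathbb F_2)$ fails the
local lifting property, arXiv:2611.31147.

\bibitem{Sh} T. Shulman, Lifting of nilpotent contractions,
arXiv:0711.2856.

\bibitem{Val} A. Valette, Cocycles d'arbres et repr\'esentations
uniform\'ement born\'ees, C. R. Acad. Sci. Paris 310 (1990).

\bibitem{V83} D. Voiculescu, Asymptotically commuting finite rank
unitary operators without commuting approximants, Acta Sci. Math.
(Szeged) 45 (1983).

\bibitem{V91} D. Voiculescu, A note on quasi-diagonal $C^*$-algebras
and homotopy, Duke Math. J. 62 (1991).

\end{thebibliography}

\end{document}
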